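\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tildecont}{{\rm \widetilde{Cont}_0}}
\newcommand{\OB}{{\rm OB}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Boundedness of the discriminant metric on overtwisted contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discriminant metric of Colin and Sandon has diameter at most $4$ on the universal cover of the contactomorphism group of every closed overtwisted contact manifold of dimension at least five. In these dimensions, a closed contact manifold with unbounded discriminant metric is therefore tight. The known approach to boundedness needs an open book with flexible pages, which no overtwisted manifold has. We replace it by a contact flow whose attractor and repeller have overtwisted complement, and whose lift to the symplectization has no recurrence over this complement.
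\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\xi=\ker\alpha)$ is a closed, connected, cooriented contact manifold of dimension $2n+1$. We write $\tildecont(M,\xi)$ for the group of contact isotopies starting at the identity, taken up to homotopy with fixed endpoints. A contactomorphism $\phi$ with $\phi^*\alpha=e^g\alpha$ has a \emph{discriminant point} at $x$ if $\phi(x)=x$ and $g(x)=0$. This notion goes back to Givental \cite{giv90} and does not depend on $\alpha$. A contact isotopy $\phi_t$ with $\phi_t^*\alpha=e^{g_t}\alpha$ is called \emph{embedded} if
\begin{equation}
M\times[0,1]\to M\times M\times\R,\qquad (x,t)\mapsto (x,\phi_t(x),g_t(x)),
\end{equation}
is an embedding. In that case $\phi_s^{-1}\phi_t$ has no discriminant points for $s\neq t$.

Colin and Sandon \cite{cs15} showed that the classes of embedded isotopies form a symmetric, conjugation invariant generating set of $\tildecont(M,\xi)$. The associated word norm $\Vert\cdot\Vert$ is the \emph{discriminant norm}, and $\Vert f^{-1}g\Vert$ is the \emph{discriminant metric}. It is a non-degenerate bi-invariant metric on every contact manifold. They proved that it is unbounded on the standard $\R P^{2n+1}$ and bounded on the standard $S^{2n+1}$, and they posed the problem of determining on which contact manifolds it is unbounded.

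On the side of boundedness, Fraser, Polterovich and Rosen \cite{fpr18} treated more general conjugation invariant norms on the standard sphere. Courte and Massot \cite{cm18} then proved that all such norms are bounded when $\xi$ is supported by an open book with flexible Weinstein pages, and that $\Vert\cdot\Vert\leq 32$ in this case. Their argument uses two facts: the skeleton of a flexible page obeys Murphy's $h$-principle for loose Legendrians \cite{mur12}, and the complement of a skeleton can be compressed into any neighbourhood of a second skeleton.

Overtwisted contact structures satisfy an $h$-principle themselves \cite{bem15}, but this method does not reach any of them. As Hedicke and Shelukhin \cite{hs24} point out, the complement of a skeleton is never overtwisted, whereas a loose Legendrian in an overtwisted manifold has overtwisted complement. The large scale geometry of $\tildecont(M,\xi)$ is poorly understood for these manifolds. For instance, Eliashberg and Polterovich \cite{ep00} asked whether they are orderable, and a first non-orderable example was found only recently by Hedicke \cite{hed26}. The following case of the problem of Colin and Sandon has remained open.

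\begin{que}\label{que:main}
Is the discriminant metric bounded on closed overtwisted contact manifolds?
\end{que}

We answer Question \ref{que:main} in all dimensions greater than three, where, to our knowledge, the answer was not known for a single example.

\begin{thm}\label{thm:main}
Let $(M,\xi)$ be a closed, connected, cooriented, overtwisted contact manifold of dimension at least $5$. Then $\Vert f\Vert\leq 4$ for all $f\in\tildecont(M,\xi)$.
\end{thm}

The proof starts from a criterion under which an isotopy becomes embedded after composition with a fast contact flow. The criterion does not ask the flow to compress or displace the support of the isotopy. It allows the flow to have both contracting and expanding zeros in the support, as long as no orbit connects them. We construct such a flow on every closed overtwisted manifold of dimension at least $5$, with an attractor and a repeller whose union has overtwisted complement. Murphy's $h$-principle applies to this union, and it reduces the theorem to isotopies that satisfy the criterion.

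\begin{rmk}
The last reduction adapts the decomposition argument of Courte and Massot \cite{cm18}, which builds on work of Burago, Ivanov and Polterovich \cite{bip08} and Tsuboi \cite{tsu08} on diffeomorphism groups. Strongly contracting flows were used to remove translated points by Cant \cite{can22} on spheres and by Hedicke and Shelukhin \cite{hs24} on open books. Our arguments need $n\geq2$, and they do not bound arbitrary conjugation invariant norms (see Question \ref{que:other norms}).
\end{rmk}

\section{Main results}

\subsection{Embedded isotopies from contact flows}\hfill

Let $\psi_T$, $T\in\R$, be the flow of a contact vector field $X$ on $M$. If $\mathcal{L}_X\alpha=h\alpha$, then
\begin{equation}\label{eq:conformal factor}
\psi_T^*\alpha=e^{g_T}\alpha,\qquad g_T(x)=\int_0^T h(\psi_t(x))\,dt.
\end{equation}
We call $(x,y)\in M\times M$ a \emph{neutral pair} if there are sequences $x_k\to x$ and $T_k\to+\infty$ such that $\psi_{T_k}(x_k)\to y$ and $g_{T_k}(x_k)$ is bounded. This is independent of $\alpha$.

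\begin{prop}\label{prop:fast flow}
Let $\phi_t$ be a contact isotopy with $\phi_s(x)\neq\phi_t(y)$ for all $s,t\in[0,1]$ and all neutral pairs $(x,y)$. Then $t\mapsto\phi_t\psi_{Nt}$ is embedded for all sufficiently large $N$.
\end{prop}

\begin{proof}
A contactomorphism with $\phi^*\alpha=e^g\alpha$ lifts to $M\times\R$ by $\widehat\phi(x,u)=(\phi(x),u+g(x))$. Lifting respects composition. An isotopy is embedded exactly when every trajectory of its lift is an injective immersion of $[0,1]$. All lifts commute with translations in $\R$, so the estimates below are uniform with respect to a product metric.

Taking $s=t$ in the assumption shows that no pair $(x,x)$ is neutral. Hence $\widehat\psi$ has neither stationary nor periodic orbits, and its generator $\widehat X$ is bounded away from zero. The velocity of a trajectory of $\widehat\phi_t\widehat\psi_{Nt}$ is $N\,d\widehat\phi_t(\widehat X)$ plus a bounded term, so it does not vanish for large $N$.

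Suppose that injectivity fails for a sequence $N_k\to\infty$. Then there are times $s_k<t_k$ and points $w_k=(x_k,0)$ with
\begin{equation}\label{eq:double point}
\widehat\psi_{T_k}(w_k)=\widehat\phi_{t_k}^{-1}\widehat\phi_{s_k}(w_k),\qquad T_k\coloneqq N_k(t_k-s_k).
\end{equation}
We may assume that $x_k\to x$, $s_k\to s$, $t_k\to t$ and $T_k\to T\in[0,\infty]$. The right side of \eqref{eq:double point} is bounded. If $T=\infty$, then $(x,\phi_t^{-1}\phi_s(x))$ is a neutral pair, contrary to the assumption. If $0<T<\infty$, then $s=t$, and $(x,0)$ is fixed by $\widehat\psi_T$, which we have excluded. If $T=0$, then the left side of \eqref{eq:double point} has distance at least $cT_k$ from $w_k$, and the right side has distance at most $C(t_k-s_k)=CT_k/N_k$ from $w_k$, for constants $c,C>0$. This is impossible for large $k$.
\end{proof}

\subsection{Admissible flows}\hfill

Let $L_+,L_-\subseteq M$ be disjoint compact invariant sets, and let $E\subseteq M\setminus(L_+\cup L_-)$ be a finite set of zeros of $X$. We say that the flow is \emph{admissible} for $(L_+,L_-,E)$ if

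(a) $L_+$ has arbitrarily small forward invariant open neighbourhoods, and $L_-$ has arbitrarily small backward invariant open neighbourhoods,

(b) every compact invariant subset of $M\setminus(L_+\cup L_-)$ is contained in $E$,

(c) for some contact form, $h<0$ on $L_+$, $h>0$ on $L_-$, and $h\neq0$ on $E$.

\noindent Note that $h$ may take both signs on $E$.

\begin{lem}\label{lem:neutral pairs}
Let $(x,y)$ be a neutral pair of an admissible flow. Then $x\notin L_+$ and $y\notin L_-$, and at least one of the statements $x\in L_-$ and $y\in L_+$ holds. If $E=\emptyset$, both hold.
\end{lem}

\begin{proof}
Let $\gamma_k$ be the orbit segment from $x_k$ to $\psi_{T_k}(x_k)$. Choose $c>0$ such that $O=\{|h|>c\}$ contains $L_+\cup L_-\cup E$. Along an orbit segment in $O$ the sign of $h$ is constant. By \eqref{eq:conformal factor}, it is therefore impossible that the $\gamma_k$ lie in $O$ after the removal of initial and final pieces of bounded duration. By (a), this rules out $x\in L_+$ and $y\in L_-$.

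Choose neighbourhoods $O_\pm\subseteq O$ of $L_\pm$ as in (a), and put $C=M\setminus(O_+\cup O_-)$. If $x\notin L_-$, we arrange that $x\notin\overline{O}_-$, so that $\gamma_k$ misses $O_-$ for large $k$. If $y\notin L_+$, we arrange in the same way that $\gamma_k$ misses $O_+$. By (b) and compactness, there is $T_0$ such that the midpoint of every orbit segment of duration $2T_0$ in $C$ lies in $O$. Thus the $\gamma_k$ cannot lie in $C$, and so $x\in L_-$ or $y\in L_+$.

If $E=\emptyset$, then for large $T_0$ there is no orbit segment of duration $2T_0$ in $C$. If $x\notin L_-$, then $\gamma_k$ enters $O_+$ within time $2T_0$ and stays there, which is impossible. Hence $x\in L_-$, and by symmetry $y\in L_+$.
\end{proof}

We say that $f\in\tildecont(M,\xi)$ \emph{fixes} a subset of $M$ if it is represented by an isotopy that fixes this subset pointwise at all times.

\begin{cor}\label{cor:norm two}
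Assume that $M$ carries a flow which is admissible for $(L_+,L_-,E)$.

(i) If $f$ fixes $L_+\cup L_-$, then $\Vert f\Vert\leq2$.

(ii) If $E=\emptyset$, $f_+$ fixes $L_+$ and $f_-$ fixes $L_-$, then $\Vert f_+f_-\Vert\leq2$.
\end{cor}

\begin{proof}
Let $\Psi_N$ be the class of $t\mapsto\psi_{Nt}$. By Lemma \ref{lem:neutral pairs}, one of the sets $L_\pm$ contains exactly one member of any given neutral pair, and both sets do if $E=\emptyset$. So Proposition \ref{prop:fast flow} applies to the identity and to $f$ in case (i), and to $f_+$ and $f_-^{-1}$ in case (ii). Now write
\begin{equation}
f=(f\Psi_N)\Psi_N^{-1},\qquad f_+f_-=(f_+\Psi_N)(f_-^{-1}\Psi_N)^{-1}
\end{equation}
with $N$ large.
\end{proof}

\subsection{Open books}\hfill

By a \emph{Legendrian complex} we mean a compact set $Y\subseteq M$ together with a compact subset $Y'$, such that $Y'$ is a finite union of submanifolds of dimension less than $n$, and $Y\setminus Y'$ is a (possibly empty) Legendrian submanifold with finitely many components.

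Contact vector fields span every tangent space. By parametric transversality, a Legendrian complex can thus be made transverse to countably many given smooth maps by a $C^\infty$-small contactomorphism supported near it. In particular, it can be moved off the image of countably many manifolds of dimension at most $n$. We refer to this as \emph{perturbing} the complex.

By a theorem of Giroux and Mohsen \cite{gir02} (see also \cite{bchh}), every closed contact manifold is an open book $\OB(W,\varphi)$ whose page $(W,\lambda)$ is a Weinstein domain. After a Weinstein homotopy \cite{ce12}, the handles of $W$ are attached in the order of their indices, with all $n$-handles on one level. The copy of the skeleton of $W$ in a page is then a Legendrian complex. The following construction is due to Giroux; see \cite{cm18} and \cite{hs24}. We recall it because we need the local model.

\begin{lem}\label{lem:open book}
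$\OB(W,\varphi)$ carries a flow which is admissible for $(L_+,L_-,\emptyset)$, where $L_\pm$ are the skeleta of two pages. A neighbourhood of $L_+$ is identified with a neighbourhood of the skeleton in $W\times\{0\}\subseteq(W\times\R,\lambda+dz)$, and there the flow has the Hamiltonian $-z$.
\end{lem}

\begin{proof}
The open book is the union of a quotient of $(W\times\R,\alpha=\lambda+dz)$ and of $\partial W\times D^2$, where $\alpha=h_1(r)\lambda|_{\partial W}+h_2(r)d\theta$ with $h_1>0>h_1'$ for $r>0$ \cite[Section 7.3]{gei08}. The return time of $\partial_z$ may be increased by any constant. We can therefore extend $\theta$ to a fibration of the complement of the binding with $\partial_z\theta>0$, in such a way that the pages $\theta=0$ and $\theta=\pi$ meet the first piece in level sets $z=0$ and $z=z_0$. We also arrange that $\sin\theta=z$ near the skeleton $L_+$ of the first page and $\sin\theta=z_0-z$ near the skeleton $L_-$ of the second.

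Let $\varrho$ be a non-decreasing function of $r$ which equals $r$ near the binding and $1$ on the first piece. For $\beta=\alpha/\varrho$, the form $d\beta$ is symplectic on the pages, so its Reeb vector field $R$ satisfies $d\theta(R)>0$. Define $X$ by $\alpha(X)=-\varrho\sin\theta$, which is a smooth function on the whole manifold. If $Z$ is the Liouville vector field of $W$, then $X=-(Z+z\partial_z)$ near $L_+$ and $X=Z+(z-z_0)\partial_z$ near $L_-$. This gives (a), (c) and the local model.

Off the binding, $d\theta(X)=-\sin\theta\,d\theta(R)$. So all limit sets of orbits lie in the invariant hypersurface $\{\varrho\sin\theta=0\}$. Within this hypersurface, $X$ is transverse to the binding. It is a negative multiple of the Liouville vector field of $\beta$ on the page $\theta=0$, and a positive multiple on the page $\theta=\pi$. Hence every non-empty compact invariant set meets $L_+\cup L_-$, which proves (b).
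\end{proof}

\begin{ex}(subcritical pages)
Let $W$ be subcritical and let $\phi_t$ be a contact isotopy. After perturbing $L_+$, and the flow with it, $L_+$ is disjoint from $\bigcup_t\phi_t(L_-)$. Cutting off the Hamiltonian of $\phi_t$ near $L_+$ gives $[\phi_t]=f_+f_-$, where $f_\pm$ fixes $L_\pm$. So the discriminant norm is at most $2$ in this case.
\end{ex}

\subsection{Overtwisted manifolds}\hfill

We use overtwistedness only through the following results.

\begin{thm}\label{thm:facts}
Let $V$ be a connected, not necessarily compact contact manifold of dimension $2n+1\geq5$.

(i) \textnormal{\cite[Theorem 1.1]{cmp19}} If $V$ is obtained by contact $(+1)$-surgery on a loose Legendrian sphere, then $V$ is overtwisted.

(ii) \textnormal{\cite[Corollary 1.4]{bem15}} If $V$ is overtwisted, then every finite disjoint union of contact manifolds diffeomorphic to $\R^{2n+1}$ has a contact embedding into $V$.

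(iii) \textnormal{\cite[Theorem 1.1]{cmp19}, \cite[Theorem 1.1]{mnps13}} A connected Legendrian submanifold of $V$ with overtwisted complement is loose.
\end{thm}

In (ii), the formal data required in \cite{bem15} exist because the components are contractible. The main step of this article is the next theorem, which is proved in Sections \ref{sec:sphere} and \ref{sec:flow}.

\begin{thm}\label{thm:flow}
Let $(M,\xi)$ be overtwisted with $n\geq2$. Then $M$ carries a flow which is admissible for a triple $(Y_+,Y_-,E)$, where $E$ consists of two points, $Y_\pm$ are Legendrian complexes, and $M\setminus(Y_+\cup Y_-)$ is overtwisted.
\end{thm}

The second step is a factorization. Its proof is given in Section \ref{sec:factorization}.

\begin{thm}\label{thm:factorization}
Let $n\geq2$, let $Y\subseteq M$ be a Legendrian complex with overtwisted complement, and let $L_+,L_-\subseteq M$ be disjoint Legendrian complexes. For every $f\in\tildecont(M,\xi)$ there is a contactomorphism $\chi$ such that $f$ is conjugate to a product $f_+f_-f_0$, where $f_\pm$ fixes $\chi(L_\pm)$ and $f_0$ fixes $Y$.
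\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Y=Y_+\cup Y_-$ from Theorem \ref{thm:flow} and $L_\pm$ from Lemma \ref{lem:open book}, applied to any open book for $M$ with Weinstein pages. Factor a conjugate of $f$ as in Theorem \ref{thm:factorization}. The conjugate by $\chi$ of the flow in Lemma \ref{lem:open book} is admissible for $(\chi(L_+),\chi(L_-),\emptyset)$. The two parts of Corollary \ref{cor:norm two} give
\begin{equation}
\Vert f\Vert\leq\Vert f_+f_-\Vert+\Vert f_0\Vert\leq4.\qedhere
\end{equation}
\end{proof}

Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure \cite{bem15}. So no condition on the underlying almost contact manifold can force unboundedness.

\begin{cor}
On a closed, connected manifold of dimension at least $5$, every almost contact structure is homotopic to a contact structure whose discriminant metric has diameter at most $4$. Every contact structure on such a manifold with unbounded discriminant metric is tight. \qed
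\end{cor}

Colin and Sandon also defined the \emph{zigzag norm}, in which each embedded piece has to be positive or negative, and they suspect it to be equivalent to the discriminant norm. The pieces in our proof are not monotone.

\begin{que}\label{que:other norms}
Are the zigzag norm and the fragmentation norm bounded on closed overtwisted contact manifolds of dimension at least $5$?
\end{que}

\section{A loose Legendrian sphere without chords}\label{sec:sphere}

We equip $J^1S^n$ with the contact form $dz-p\,dq$. The Hamiltonian $-z$ generates the \emph{radial flow} $(q,p,z)\mapsto(q,e^{-t}p,e^{-t}z)$. Let $s:S^n\to[-1,1]$ be the height function. Its $1$-jet $j^1s$ is disjoint from the zero section. The purpose of this section is to construct the sphere on which we will perform surgery.

\begin{prop}\label{prop:sphere}
Let $n\geq2$. Every open neighbourhood $\mathcal{O}$ of $j^1s$ contains a Legendrian sphere $\Lambda$ with the following properties.

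(i) $\Lambda$ is nowhere tangent to the radial flow and meets each orbit at most once.

(ii) $0$ is a regular value of $z|_\Lambda$, and some diffeomorphism $\Lambda\to S^n$ maps $\Lambda\cap\{z\leq0\}$ onto a hemisphere.

(iii) The projection $\Lambda\to S^n$ has degree $\pm1$.

(iv) $\Lambda$ is loose in $\mathcal{O}$.
\end{prop}

The sphere is glued from two different Lagrangian disc fillings of one Legendrian. Such doubles were considered by Ekholm \cite{ekh16}. We choose the fillings so that a loose chart is visible in the front.

\subsection{A knot with two pinches}\hfill

We describe fronts by words, read from left to right, with the strands numbered from the top. The letter $l_i$ is a left cusp that creates strands in positions $i,i+1$. The letter $r_i$ is a right cusp that closes them, and $\sigma_i$ is a crossing between them. To \emph{pinch} the strands $i,i+1$ means to insert $r_il_i$.

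\begin{lem}\label{lem:knot}
There are a Legendrian knot $\Delta\subseteq J^1\R$ and a rectangle that meets its front in exactly three horizontal segments, such that pinching either the upper two or the lower two segments gives a link which is Legendrian isotopic to the standard two-component unlink.
\end{lem}

\begin{proof}
Consider the tangle with three strands on either side given by
\begin{equation}
T=l_2\,l_4\,\sigma_1\sigma_3\sigma_5\,\sigma_2\sigma_4\sigma_6\,r_5\,r_3.
\end{equation}
Its three arcs join the left ends $1$ and $2$, the right ends $2$ and $3$, and the left end $3$ to the right end $1$. So the closure of $T$ in $J^1S^1$ is connected. Using planar isotopies and the Legendrian Reidemeister moves
\begin{equation}
l_i\sigma_{i+1}r_i=1,\qquad \sigma_i\sigma_{i+1}r_i=r_{i+1},\qquad l_i\sigma_{i+1}\sigma_i=l_{i+1},
\end{equation}
we compute
\begin{equation}
\begin{split}
Tr_1&=l_2l_4\sigma_3\sigma_5(\sigma_1\sigma_2r_1)\sigma_2\sigma_4r_3r_1
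=l_2l_4\sigma_3\sigma_5r_2\sigma_2\sigma_4r_3r_1\\
&=l_2(l_2\sigma_3r_2)\sigma_3\sigma_2\sigma_4r_3r_1
=(l_2\sigma_3\sigma_2)\sigma_4r_3r_1=(l_3\sigma_4r_3)r_1=r_1.
\end{split}
\end{equation}
Up to planar isotopy, the front of $T$ is invariant under rotation by $\pi$. Hence also $l_2T=l_2$. Pinching the closure of $T$ along the upper or the lower two closing strands therefore gives the closure of $r_1l_1$ or of $r_2l_2$. Each of these consists of a parallel copy of the zero section and a standard unknot split from it.

Now take a standard unknot in $J^1\R$ whose front has a horizontal segment. Identify a neighbourhood of it with a neighbourhood of the zero section in $J^1S^1$, by a translation along that segment. After scaling the fibres, the closure of $T$ and the above isotopies lie in this neighbourhood. Let $\Delta$ be the image of the closure, with the three closing strands placed along the horizontal segment.
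\end{proof}

\subsection{A Legendrian plane}\hfill

We use coordinates $(q,s,p,p_s,z)$ on $J^1\R^2$.

\begin{lem}\label{lem:plane}
There is a Legendrian surface $\Pi\subseteq J^1\R^2$, equal to the zero section outside of a compact set, with the following properties.

(i) The map $(q,s,p,z-sp_s):\Pi\to\R^4$ is an embedding.

(ii) $0$ is a regular value of $s|_\Pi$. There is a diffeomorphism $\Pi\to\R^2$ which is the identity outside of a compact set and preserves the sign of $s$.

(iii) In some box, the front of $\Pi$ is the product of an interval in the $q$-axis with a zigzag in the $(s,z)$-plane.
\end{lem}

\begin{proof}
Place $\Delta$ above the zero section of $J^1\R$, and let $\Delta'$ be the cusp connected sum of the two, formed away from the rectangle. Pinching the neck undoes the connected sum. We define two movies of fronts that lead from $\Delta'$ to the zero section. The first begins by pinching the upper two segments in the rectangle, and the second begins by pinching the lower two. Both then pinch the neck, move the resulting link by a compactly supported Legendrian isotopy to the union of the zero section and two small eyes, and finally shrink the eyes.

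These are the elementary moves of \cite{ehk16}. For pinching and shrinking we use two sheets of the form
\begin{equation}\label{eq:local model}
z=z_0\pm c\,w(q,t)^{3/2},\qquad w\geq0,
\end{equation}
where $t$ is the time of the movie and $c>0$. Let $\kappa(t)$ increase from $0$ to $2$, with $\kappa'>0$ where $0<\kappa<2$. For a pinch we take $w=1-\kappa(t)b(q)$. Here $b$ is a bump function which equals $1$ on an interval and has $b'\neq0$ where $0<b<1$. For shrinking an eye we take $w=1-(q-q_0)^2-\kappa(t)$. In both cases $0$ is a regular value of $w$, and $\partial_tw\leq0$.

The two movies are the fronts of Legendrian surfaces $\Pi_\pm\subseteq J^1\R^2$, in coordinates $(q,t,p,p_t,z)$. They are cylindrical over $\Delta'$ for $t\leq0$ and equal to the zero section for $t\geq1$. Each of the two pinches splits off a circle, and the circles are capped by discs. So $\Pi_\pm\cap\{0\leq t\leq1\}$ is a strip.

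We claim that $\pi_\mu=(q,t,p,z-\mu p_t)$ is injective on $\Pi_\pm$ for small $\mu>0$. The map $\pi_0$ is injective, and it is an immersion away from the critical points of $t|_{\Pi_\pm}$. These lie on the cusp edges $\{w=0\}$. So for small $\mu$, two points with the same image under $\pi_\mu$ would have to lie on the two sheets of one of the models \eqref{eq:local model}, over the same $(q,t)$. On these sheets,
\begin{equation}
z-\mu p_t=z_0\pm c\,w^{1/2}\left(w-\tfrac32\mu\,\partial_tw\right),
\end{equation}
and the two values differ when $w>0$. This proves the claim.

Define $\Pi$ to be cylindrical over $\Delta'$ for $|s|\leq1$, and for $\pm s\geq1$ substitute $t=\mu\log|s|$ in the front of $\Pi_\pm$. Then $sp_s=\mu p_t$, so the map in (i) is injective. It is an immersion for $|s|<1$. It is also an immersion for $s\neq0$, since the kernel of $d(q,s,p,z-sp_s)$ is spanned by $\partial_{p_s}+s\partial_z$, on which the contact form takes the value $s$. This proves (i), and (ii) follows from the description of $\Pi_\pm$ as strips.

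For (iii), consider the rectangle over the interval where $b=1$, and let $|s|$ run up to the end of the first pinch. The front there does not depend on $q$. Its middle sheet meets the upper sheet in a cusp edge at some $s>0$, and the lower sheet in a cusp edge at some $s<0$. There are no other sheets, so this is a zigzag.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sphere}]
Identify the complement of the poles in $S^n$ with $S^{n-1}\times(-1,1)$, with $s$ as the second coordinate, and embed $\R\times S^{n-2}$ into $S^{n-1}$. Rescaling $s$ does not affect Lemma \ref{lem:plane}. We can thus replace the zero section over $\R\times S^{n-2}\times(-1,1)$ by the product of $\Pi$ with the zero section of $T^*S^{n-2}$. This gives a Legendrian sphere $\Lambda_*\subseteq J^1S^n$ whose projection has degree $\pm1$, and the regular level $\{s=0\}$ divides it like an equator.

By Lemma \ref{lem:plane}(iii), $\Lambda_*$ meets an open set $C\times T^*B$ in the product of a zigzag arc with the zero section, where $C$ is a box in $J^1\R$ and $B$ is an $(n-1)$-ball. Since the fibres of $T^*B$ are unbounded, this set contains a relatively compact loose chart \cite[Section 4]{mur12}.

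View $J^1S^n$ as a vector bundle and put $\Lambda=j^1s+\eps\Lambda_*$. This is the image of $\Lambda_*$ under a contactomorphism. For small $\eps>0$, both $\Lambda$ and the image of the loose chart lie in $\mathcal{O}$, and $z|_\Lambda$ corresponds to the function $s+\eps z$ on $\Lambda_*$. This gives (ii), (iii) and (iv).

Lemma \ref{lem:plane}(i) says that the quotient map $v\mapsto[v]$ onto $J^1S^n/\R j^1s$ embeds $\Lambda_*$. Choose a fibrewise linear function $\ell$ with $\ell(j^1s)=1$. On $\{\ell>0\}$, the radial orbits are the fibres of $v\mapsto[v]/\ell(v)$. This map sends $j^1s+\eps v$ to $\eps[v]/(1+\eps\ell(v))$, so it embeds $\Lambda$ for small $\eps$. This proves (i).
\end{proof}

\section{Proof of Theorem \ref{thm:flow}}\label{sec:flow}

\subsection{Extending a flow over a surgery}\hfill

Let $M_0$ be an open book with the flow $\psi$ of Lemma \ref{lem:open book}, generated by $X$ with Hamiltonian $H$. Put $U_0=M_0\setminus(L_+\cup L_-)$. Every orbit in $U_0$ runs from $L_-$ to $L_+$. As in the proof of Lemma \ref{lem:neutral pairs}, it meets the complement of small neighbourhoods $O_\pm$ in a time interval of bounded length. So $\R$ acts freely and properly on $U_0$, and $U_0\to U_0/\R$ is a trivial principal bundle.

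\begin{prop}\label{prop:surgery}
Let $\Lambda\subseteq U_0$ be a Legendrian sphere whose projection to $U_0/\R$ is an embedding. Assume that $0$ is a regular value of $H|_\Lambda$, and that $\Lambda$ is parametrized by $S^n$ in such a way that $\Lambda\cap\{H\geq0\}$ is the hemisphere $\{q_1\geq0\}$. Then the result $M_1$ of contact $(+1)$-surgery on $\Lambda$ carries a flow which is admissible for $(L_+,L_-,E)$, where $E$ consists of two points.
\end{prop}

In the language of \cite{hh18}, the two points belong to a contact $(n+1)$-handle attached along $\Lambda$ and to a dual $n$-handle. We give a direct construction.

\begin{proof}
\emph{Step 1: normal form.} Identify a neighbourhood of $\Lambda$ with a neighbourhood of the zero section in $J^1S^n$. Multiplication of $1$-jets by a positive function on $S^n$ is a contactomorphism, so we may assume that $H=q_1$ on $\Lambda$, with respect to $dz-p\,dq$. We claim that we can achieve $H=q_1$ near $\Lambda$.

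Extend $\Lambda$ to a section $\Sigma$ of $U_0\to U_0/\R$. Let $X_\tau$ be the contact vector field of $H_\tau=(1-\tau)H+\tau q_1$. Along $\Lambda$, the difference $X_\tau-X$ is tangent to $\Lambda$, so $X_\tau$ is transverse to $\Sigma$ there. Near $\Lambda$ we can thus solve
\begin{equation}
dK_\tau(X_\tau)-(\partial_zH_\tau)K_\tau=q_1-H,\qquad K_\tau|_\Sigma=0.
\end{equation}
This equation says that $[X_\tau,X_{K_\tau}]=\partial_\tau X_\tau$. Its right side vanishes on $\Lambda$, hence so do $K_\tau$ and $dK_\tau$. The isotopy generated by $K_\tau$ therefore fixes $\Lambda$, exists near $\Lambda$ up to time $1$, and maps $X$ to $X_1$. This proves the claim.

\emph{Step 2: the surgery.} On $\R^{n+1}\times\R^{n+1}$ consider
\begin{equation}
\lambda_0=2x\cdot dy+y\cdot dx,\qquad Z=2x\,\partial_x-y\,\partial_y,\qquad \rho=|x||y|^2.
\end{equation}
Here $Z$ is the Liouville vector field of $\lambda_0$, and $\rho$ is $Z$-invariant. The orbit spaces
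\begin{equation}
N_0=\{x\neq0\}/Z\cong\{|x|=1\},\qquad N_1=\{y\neq0\}/Z\cong\{|y|=1\}
\end{equation}
are the two sides of a Weinstein handle, and they agree away from $\{\rho=0\}$. We identify $N_0$ with $J^1S^n$ by taking $q=x$, $z=2x\cdot y$, and $p$ the component of $y$ orthogonal to $x$. Then $\Lambda=\{y=0\}$. The manifold $M_1$ is obtained by replacing $\{\rho\leq\delta\}\subseteq N_0$ with $\{\rho\leq\delta\}\subseteq N_1$ for a small $\delta>0$. Put $\Lambda'=\{x=0\}\subseteq N_1$ and $U_1=M_1\setminus(L_+\cup L_-)$.

Contact vector fields on $N_0$ and $N_1$ correspond to functions $H$ with $dH(Z)=H$, through the equations $\dot x=-\partial_yH$, $\dot y=\partial_xH$. The Hamiltonian $q_1$ corresponds to $x_1|y|\rho^{-1/2}$. For $0<\delta_1<\delta_2<\delta$, choose a smooth positive function $\gamma(\rho)$ which equals a constant $c$ for $\rho\leq\delta_1$ and equals $\rho^{-1/2}$ for $\rho\geq\delta_2$, such that
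\begin{equation}
m\coloneqq-\rho\gamma'/\gamma\in(0,\tfrac12]\qquad\text{for }\rho>\delta_1.
\end{equation}
We extend the flow to $M_1$ by the Hamiltonian $x_1G$, where $G=|y|\gamma(\rho)$.

The old flow on $N_0$ is a fibrewise translation, and $\{\rho\leq\delta_2\}$ is fibrewise convex. Since the action on $U_0$ is proper and $\Lambda\subseteq\Sigma$, for small $\delta_2$ every old orbit meets $\{\rho\leq\delta_2\}$ in a connected set. So the old orbit of any point outside of this set avoids it in one time direction. In that direction it is also a new orbit, and it converges to $L_+$ or $L_-$. Hence every compact invariant subset of $U_1$ lies in $A=\{\rho\leq\delta_2\}\subseteq N_1$. This remains true if we change the flow in the interior of $A$.

\emph{Step 3: the invariant subsets of $A$ lie in $\Lambda'$.} For the Hamiltonian $x_1G$ we have $\dot y_1=G+x_1\partial_{x_1}G$ and $\dot G=G\,\partial_{y_1}G$. The $Z$-invariant function $y_1/G$ therefore satisfies
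\begin{equation}\label{eq:lyapunov}
\frac{d}{dt}\frac{y_1}{G}=1-m\frac{x_1^2}{|x|^2}-(1-2m)\frac{y_1^2}{|y|^2}\geq m+(1-2m)\left(1-\frac{y_1^2}{|y|^2}\right)\geq0.
\end{equation}
From now on we work on the slice $\{|y|=1\}$, where $\rho=|x|$. The derivative \eqref{eq:lyapunov} vanishes only on the two discs $\{|x|\leq\delta_1,\ y=\pm e_1\}$. For $|x|\leq\delta_1$, we make the vector field tangent to the slice by adding $cy_1Z$, and obtain
\begin{equation}\label{eq:flow}
\dot x=c(2y_1x-x_1y),\qquad \dot y=c(e_1-y_1y),\qquad h=cy_1.
\end{equation}
On the two discs this reads $\dot x=\pm c(2x-x_1e_1)$. So their only invariant points are the hyperbolic zeros $a_\pm=(0,\pm e_1)$, and all other orbits leave them. By \eqref{eq:lyapunov}, a non-constant orbit contained in $A$ runs from $a_-$ to $a_+$. It thus lies in the unstable manifold of $a_-$, which is $\Lambda'\setminus\{a_+\}$.

\emph{Step 4: breaking the connection.} Let $\nu$ be a function on the slice, supported in $\{|x|<\delta_1\}$. We require that for $|x|\leq\delta_1/2$ it is a non-negative function of $y_1$ which is positive at $0$ and vanishes for $|y_1|\geq\frac12$. Add $\eps\nu$ to the Hamiltonian. As $\eps\to0$, orbits contained in $A$ accumulate only on unperturbed orbits contained in $A$. By Step 3, for small $\eps>0$ all of them lie in $\{|x|<\delta_1/2\}$.

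On the slice, $\lambda_0=d\zeta+x\cdot dy$ with $\zeta=x\cdot y$. So the contact vector field of a function $\nu(y)$ has $\dot y=0$ and $\dot\zeta=\nu$. Together with \eqref{eq:flow}, this shows that an orbit contained in $A$ satisfies
\begin{equation}
\dot y_1=c(1-y_1^2),\qquad \dot\zeta=cy_1\zeta+\eps\nu(y_1).
\end{equation}
If $y=\pm e_1$, the orbit is $a_\pm$ as before. Otherwise $y_1$ increases from $-1$ to $1$. Since $\zeta$ is bounded in backward time, it vanishes while $y_1\leq-\frac12$. It is then positive when $y_1=\frac12$, and it grows exponentially afterwards. This is a contradiction.

Thus (b) holds with $E=\{a_+,a_-\}$. We have $h(a_\pm)=\pm c$, and the flow is unchanged near $L_\pm$, so (a) and (c) hold as well.
\end{proof}

\subsection{Realizing a given overtwisted manifold}\hfill

Let $S_0=\OB(D^*S^n,{\rm id})\cong S^n\times S^{n+1}$, and let $K$ be the zero section in the page $\theta=0$. Using the radial flow, we move the sphere $\Lambda$ of Proposition \ref{prop:sphere} and its loose chart into a small neighbourhood of $K$. Let $S$ be the result of contact $(+1)$-surgery on $\Lambda\subseteq S_0$, parametrized as in Proposition \ref{prop:sphere}(ii). It does not depend on how far we flow. Since $n\geq2$ and $\Lambda$ generates $H_n(S_0)$, the manifold $S$ is a homotopy sphere. In particular, the complement of a point in $S$ is diffeomorphic to $\R^{2n+1}$.

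Now let $M$ be overtwisted. By Theorem \ref{thm:facts}(ii), the complement of a Darboux ball in $S$ embeds into $M$. Replacing its image by a standard ball, we get a closed contact manifold $M'$ with $M\cong M'\#S$. Write $M'=\OB(W',\varphi)$, and join $W'$ to $D^*S^n$ by a Weinstein $1$-handle to obtain $W$. We attach the handle at a generic point of $\partial W'$ and at a covector over a pole of $S^n$. The skeleton of $W$ is the union of the skeleton of $W'$, an arc and $K$, so it is a Legendrian complex.

Attaching a $1$-handle to the page amounts to a contact connected sum at points of the binding \cite{vk17}. Hence
\begin{equation}
M_0\coloneqq\OB(W,\varphi\cup{\rm id})\cong M'\#S_0
\end{equation}
by a contactomorphism which is the identity near $K$. It follows that contact $(+1)$-surgery on $\Lambda\subseteq M_0$ gives $M'\#S\cong M$.

Near $K$, the flow of Lemma \ref{lem:open book} on $M_0$ is the radial flow of $J^1K$. There $L_+$ consists of $K$ and a ray in $\{z=0\}$ over a pole. Both are disjoint from $j^1s$. If we choose $\mathcal{O}$ in Proposition \ref{prop:sphere} disjoint from them, then $\Lambda$ lies in $U_0$, is loose in $U_0$, and satisfies the assumptions of Proposition \ref{prop:surgery}. So $M$ carries a flow which is admissible for $(Y_+,Y_-,E)$ with $Y_\pm=L_\pm$. Finally, $M\setminus(Y_+\cup Y_-)$ is the result of contact $(+1)$-surgery on the loose sphere $\Lambda\subseteq U_0$. It is overtwisted by Theorem \ref{thm:facts}(i). \qed

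\section{Proof of Theorem \ref{thm:factorization}}\label{sec:factorization}

We follow the strategy of \cite{cm18}, where $Y$ is the skeleton of a flexible page. Here $Y$ is unrelated to $L_\pm$, and its loose charts will in general meet $L_\pm$, so we give the argument in full.

Recall that a \emph{formal Legendrian embedding} is a smooth embedding together with a homotopy of its differential, through monomorphisms, to a Legendrian monomorphism. Forgetting the homotopy is a Serre fibration. We use Murphy's $h$-principle in the following form.

\begin{thm}\label{thm:murphy}\textnormal{\cite{mur12}, \cite[Section 2]{cm18}}
Let $\Theta$ be a properly embedded Legendrian with finitely many components in a contact manifold $V$ of dimension at least $5$. Let $Q$ be a union of disjoint loose charts, one for each component, each meeting only that component. Let $e_u:\Theta\to V$, $u\in D^k$, $k\geq0$, be a family of formal Legendrian embeddings which are genuine for $u\in\partial D^k$. Assume that $e_u^{-1}(Q)=\Theta\cap Q$, and that $e_u$ is the genuine inclusion on $\Theta\cap Q$ and outside of a compact set. Then the family is homotopic, relative to $\partial D^k$ and with compact support, to a family of Legendrian embeddings.
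\end{thm}

The references state this for one component. For several, one treats them in turn. Each homotopy is chosen to avoid the other loose charts and the ends of the other components, and it is extended to the remaining components by smooth isotopy extension. The finished component is then made stationary by contact isotopy extension and removed from $V$.

Let $\phi_t$ represent $f$, and put $\Theta=Y\setminus Y'$ and $V=M\setminus Y'$. We will repeatedly replace the pair $(L_+,L_-)$ by its image under a contactomorphism without changing the notation. The composition of these contactomorphisms is $\chi$.

\subsection{Fixing the loose charts}\hfill

The complement of $Y$ is connected and overtwisted. By Theorem \ref{thm:facts}(ii), it contains any finite number of disjoint overtwisted balls. Join them by disjoint tubes to small neighbourhoods of points of $\Theta$, and apply Theorem \ref{thm:facts}(iii) in each of the resulting open sets. We obtain three loose charts for each component of $\Theta$. We may assume that their closures are pairwise disjoint, that each closure is star-shaped in a Darboux chart with respect to the contact dilation, and that it meets $Y$ in a closed disc in $\Theta$. Write $Q=Q_1\sqcup Q_2\sqcup Q_3$ for the union of the closures, where each $Q_i$ contains one chart for each component. Let $P_0$ be the finite set of their centres.

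Perturb $L_+\cup L_-$ so that it misses $\bigcup_t\phi_t(Y'\cup P_0)$, which has dimension at most $n$. Cutting off the contact dilations gives a contactomorphism $\sigma$, isotopic to the identity and supported away from $Y'$, which maps $Q$ so close to $P_0$ that $\phi_t\sigma(Q)$ misses $L_+\cup L_-$ for all $t$. Replace $\phi_t$ by $\sigma^{-1}\phi_t\sigma$ and $L_\pm$ by $\sigma^{-1}(L_\pm)$. Then $\phi_t(Y'\cup Q)$ misses $L_+\cup L_-$ for all $t$.

By cutting off the Hamiltonian of $\phi_t$, we find an isotopy $\eta_t$ which is the identity near $L_+\cup L_-$ and agrees with $\phi_t$ near $Y'\cup Q$. All later changes of $L_\pm$ are small, so $[\eta_t]$ can be absorbed into $f_+$. After replacing $\phi_t$ by $\eta_t^{-1}\phi_t$, we may thus assume that $\phi_t$ is the identity near $Y'\cup Q$. After a further perturbation, $L_+\cup L_-$ is disjoint from $Q\cup Y\cup\phi_1(Y)$.

\subsection{A smooth factorization}\hfill

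Choose a relatively compact open set $O\subseteq\Theta$ with $\overline O\cap Q=\emptyset$, such that $\phi_t$ fixes $\Theta\setminus O$ pointwise. Let $\mathcal{E}$ be the space of smooth embeddings $e:\Theta\to V$ which agree with the inclusion outside of $O$ and satisfy $e(\overline O)\cap Q=\emptyset$.

\begin{lem}\label{lem:smooth}
The path $\phi_t|_\Theta$ is homotopic in $\mathcal{E}$, with fixed endpoints, to a path of embeddings that miss $L_-$ followed by a path of embeddings that miss $L_+$.
\end{lem}

\begin{proof}
Let $F:\Theta\times[0,1]\to V$ be a small generic perturbation, on $O\times[0,1]$, of $(p,t)\mapsto\phi_t(p)$. The paths $F(\cdot,t)$ and $\phi_t|_\Theta$ are joined by a short homotopy in $\mathcal{E}$, during which their endpoints miss $L_+\cup L_-$. So it suffices to treat $F$.

Call $p\in O$ \emph{bad} if for some $t$ either $F$ is not an immersion at $(p,t)$, or $F(p,t)$ has a second preimage. Such a preimage lies in $O\times[0,1]$, since each $F(\cdot,t)$ is an embedding and $F$ is stationary outside of $O$. A generic map from dimension $n+1$ to dimension $2n+1$ has isolated singular points and a one-dimensional set of double points. So the set $B$ of bad points is covered by countably many curves, and $F(B\times[0,1])$ is covered by countably many surfaces.

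As $n\geq2$, we can perturb $L_-$ so that it misses $F(B\times[0,1])$ and is transverse to $F$. Then
\begin{equation}
P=\{p\in\Theta\,|\,F(p,t)\in L_-\text{ for some }t\}
\end{equation}
is a finite subset of $O\setminus B$. Keeping $L_-$ fixed, perturb $L_+$ so that it misses the arcs $F(P\times[0,1])$. Since $F$ is proper and $P$ contains no bad points, $P$ has a neighbourhood $N\subseteq O$ such that $F$ embeds $N\times[0,1]$, and $F(N\times[0,1])$ is disjoint from $L_+$ and from $F((\Theta\setminus N)\times[0,1])$.

Let $\kappa:\Theta\to[0,1]$ be supported in $N$ and equal to $1$ on $P$. By the choice of $N$, the maps
\begin{equation}
e_{u,v}(p)=F\big(p,\,(1-\kappa(p))u+\kappa(p)v\big),\qquad 0\leq v\leq u\leq1,
\end{equation}
belong to $\mathcal{E}$. On the edge $u=v$ of this triangle we have $e_{u,u}=F(\cdot,u)$. On the edge $v=0$ the embeddings miss $L_-$, because the points of $P$ stay at time $0$. On the edge $u=1$ their images lie in $F(\Theta\times\{1\})\cup F(N\times[0,1])$, which misses $L_+$.
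\end{proof}

\subsection{Applying the $h$-principle}\hfill

Lemma \ref{lem:smooth} gives a triangle of smooth embeddings, one edge of which is the Legendrian isotopy $\phi_t|_\Theta$. The triangle deformation retracts onto this edge. It therefore lifts to a triangle of formal Legendrian embeddings which are genuine on this edge, near $Q$, and outside of a compact subset of $\Theta$.

We now apply Theorem \ref{thm:murphy} to the cells of the triangle in order of dimension, and each time we attach the resulting homotopy to the family. First we make the opposite vertex a Legendrian embedding $e_*$. For this we use the charts in $Q_1$ and work in $V\setminus(L_+\cup L_-\cup Q_2\cup Q_3)$. Next we make the two adjacent edges Legendrian, using $Q_2$ and working in $V\setminus(L_-\cup Q_3)$ and $V\setminus(L_+\cup Q_3)$, respectively. Finally we make the interior Legendrian, using $Q_3$ and working in $V$. Removing the unused charts does not disconnect any component of $\Theta$, and it keeps these charts fixed for the later steps.

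Thus $\phi_t|_\Theta$ is homotopic, through compactly supported Legendrian isotopies with fixed endpoints, to an isotopy in $V\setminus L_-$ from the inclusion to $e_*$, followed by an isotopy in $V\setminus L_+$ from $e_*$ to $\phi_1|_\Theta$. Extend these two isotopies to contact isotopies with compact support in $V\setminus L_-$ and $V\setminus L_+$, respectively, and denote their classes by $f_-$ and $f_+$. Then $f_\pm$ fixes $L_\pm$.

The class $f_0=f_-^{-1}f_+^{-1}[\phi_t]$ is represented by an isotopy with compact support in $V$ whose restriction to $\Theta$ is a contractible loop of Legendrian embeddings. By parametric Legendrian isotopy extension, this isotopy is homotopic with fixed endpoints to one that has compact support in $V$ and fixes $\Theta$ pointwise. Hence $f_0$ fixes $Y=Y'\cup\Theta$, and $[\phi_t]=f_+f_-f_0$. \qed

\end{document}
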